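\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\var}{\operatorname{var}^{+}}
\def\bmat{\left[\begin{matrix}}
\def\emat{\end{matrix}\right]}

\title{\LARGE \bf Calibrated Forecasts\\ and Nash Equilibria in Symmetric Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a deterministic polynomial-time algorithm that finds a symmetric $0.174$-approximate Nash equilibrium (NE) in every symmetric bimatrix game with payoffs in $[0,1]$. The best guarantee in the literature is $1-1/\sqrt2+\delta\approx 0.293$. The algorithm runs a recursion from online calibration to produce a martingale of mixed strategies that predicts the best responses to its own weighted averages. We show that its guarantee is governed by a problem in which the game does not appear: find a monotone path $W$ of small matrices along which $W-W^TW$ increases as little as possible. For arbitrary bimatrix games, the method finds a profile whose two regrets sum to at most $0.348$, and hence a $0.259$-NE. For symmetric games with $k$ players, it finds a symmetric $\left(1-\frac{2}{k}(1-2^{-k})+\delta\right)$-NE. For three players this is $\frac{5}{12}+\delta$, below the known bound of $\frac12+\delta$. Finally, we interpret the method as a way of rounding a semidefinite relaxation that places no condition on rank.
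\end{abstract}

{\bf Keywords}: Nash equilibria, approximation algorithms, calibration, semidefinite programming.

\section{Introduction}\label{sec:intro}

Let two players receive their payoffs from matrices $A,B\in[0,1]^{n_1\times n_2}$, and write $\triangle_n$ for the set of probability vectors in $\mathbb{R}^n$. At a profile $(x,y)\in\triangle_{n_1}\times\triangle_{n_2}$, the \emph{regrets} of the players are
$$\epsilon_A(x,y)=\max_i\, e_i^TAy-x^TAy,\qquad \epsilon_B(x,y)=\max_j\, x^TBe_j-x^TBy.$$
The profile is an \emph{$\epsilon$-Nash equilibrium} ($\epsilon$-NE) if both regrets are at most $\epsilon$. The game is \emph{symmetric} if $B=A^T$. In that case both regrets at $(x,x)$ equal
$$\epsilon(x)=\max_i\, e_i^TAx-x^TAx,$$
and we call $x$ a \emph{symmetric $\epsilon$-NE} if $\epsilon(x)\le\epsilon$.

Every game has an exact equilibrium, and every symmetric game has a symmetric one~\cite{nash}, but finding one is PPAD-complete~\cite{dgp,cdt}. For constant $\epsilon$ there is a quasi-polynomial algorithm~\cite{lmm}. Rubinstein~\cite{rubinstein} showed that, under the exponential time hypothesis for PPAD, there is a positive $\epsilon$ for which no polynomial algorithm exists. The question that remains is how small $\epsilon$ can be made in polynomial time.

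For general games, the guarantee went from $\frac12$~\cite{dmp} through $0.364$~\cite{bbm} and $0.3393+\delta$~\cite{ts} to $\frac13+\delta$~\cite{dfm}, and recently to about $0.30954+\delta$~\cite{lili}. Here and below, $\delta$ is an arbitrary positive constant. For symmetric games, Kontogiannis and Spirakis~\cite{ks} obtained $\frac13+\delta$, and Soleymani, Jaillet, and Farina~\cite{sjf} recently obtained $1-1/\sqrt2+\delta$. With $k$ players, a guarantee of $1-\frac1k$ is classical~\cite{bgr,hrs}. Li, Li, and Deng~\cite{lld} reach $\frac12+\delta$ for three players, and the extension technique of~\cite{hrs} turns this into $1-\frac1{k-1}+\delta$ for $k\ge3$. Under the hypothesis above, any guarantee must tend to one as $k$ grows, even for symmetric games~\cite{dlwz}.

Ahmadi and Zhang~\cite{az} approached the problem through semidefinite programming (SDP). The solutions of their relaxation contain correlated equilibria, and they showed that a solution of rank two can be rounded to a $\frac5{11}$-NE, or to a $\frac13$-NE in a symmetric game. They asked whether such a solution can be found efficiently, which would have improved the bound for symmetric games. They also asked about general games and about games with more players. For general games, the route through rank two now appears to be closed: assuming the PCP conjecture for PPAD, it is PPAD-hard to find a correlated equilibrium that is a mixture of a constant number of product distributions~\cite{cdfgp}.

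In this paper we pursue the same goal by asking the correlated equilibrium for a different kind of structure. We let its rank be arbitrary, but we construct it together with a martingale that reveals the correlation a little at a time. The expected best-response payoff against a weighted average of this martingale, and the expected payoff of that average against itself, are then linear combinations of the same numbers. Most of the two combinations cancel.

\subsection{Organization and Contributions of the Paper}

In Section~\ref{sec:alg}, we describe the algorithm. Its inner recursion (Section~\ref{sec:rec}) is not new. It is a version of the calibration algorithms of Peng~\cite{peng} and of Fishelson, Golowich, Mohri, and Schneider~\cite{fgms}, which build on the tree-structured swap regret algorithms of~\cite{ddfg,pr}. Our contribution is the way its forecasts are combined, and the analysis of the resulting regret.

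In Section~\ref{sec:bounds}, we bound the regret of the output in terms of a path of matrices that we call a schedule (Theorem~\ref{thm:schedule}). We then exhibit a $2\times2$ schedule that gives our main result, a polynomial-time algorithm for symmetric $0.174$-Nash equilibria (Theorem~\ref{thm:main}). In Section~\ref{sec:general}, we pass to games that are not symmetric. We obtain regrets that sum to at most $0.348$ and a $0.259$-NE (Theorem~\ref{thm:general}), as well as a guarantee proportional to the distance of the game from a strictly competitive one (Theorem~\ref{thm:competitive}). In Section~\ref{sec:many}, we improve the known bound for symmetric $k$-player games for every $k\ge3$ (Theorem~\ref{thm:many}), and we obtain the same bound on the average regret in arbitrary $k$-player games. Section~\ref{sec:sdp} relates the method to the relaxation of~\cite{az}, and Section~\ref{sec:future} lists open questions.

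We do not determine the best constant achievable in polynomial time, and we do not claim that $0.174$ is the limit of the method. The polynomials that bound our running times have very large degree.

\section{The Formulation of our Algorithm}\label{sec:alg}

Until Section~\ref{sec:general}, we fix a symmetric game given by a rational matrix $A\in[0,1]^{n\times n}$ with $n\ge2$. We use the following notation.
\begin{itemize}
\setlength{\itemsep}{1pt}\setlength{\parskip}{0pt}
\renewcommand\labelitemi{$\cdot$}
\item $[N]$ is the set $\{1,\ldots,N\}$, and $t_+=\max\{t,0\}$.
\item $\langle X,Y\rangle=\sum_{i,j}X_{ij}Y_{ij}$ for matrices of the same size.
\item $\triangle_n^m$ is the set of $m$-tuples $z=(z_1,\ldots,z_m)$ of mixed strategies. We call the indices $\theta\in[m]$ \emph{classes}.
\item $\var(f)$ is the \emph{total increase} of $f:[0,1]\to\mathbb{R}$, that is, the supremum of $\sum_i\left(f(t_i)-f(t_{i-1})\right)_+$ over all partitions $0=t_0<\cdots<t_N=1$.
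\end{itemize}
We will use several times that
\begin{equation}\label{eq:tv}
|a^T(x-x')|\le\tfrac12\|x-x'\|_1\qquad\text{for all }a\in[0,1]^n\text{ and }x,x'\in\triangle_n.
\end{equation}

\subsection{A Recursion that Predicts its Own Output}\label{sec:rec}

Fix a rational accuracy $\eta\in(0,1)$ and set
\begin{equation}\label{eq:HL}
H=\lceil 4/\eta\rceil,\qquad L=\left\lceil 32\,\lceil\log_2 n\rceil/\eta^2\right\rceil .
\end{equation}
Let $F:(\triangle_n^m)^L\to\triangle_n^m$ be any function, not necessarily continuous. We think of its $L$ arguments as forecasts of its value. Algorithm~\ref{alg:forecast} is started with an empty list of arguments.

\begin{algorithm}[H]
\caption{\textsc{Forecast}$(z^1,\ldots,z^j)$}\label{alg:forecast}
\begin{algorithmic}[1]
\State If $j=L$, return $F(z^1,\ldots,z^L)$.
\State Let $v_0\in\triangle_n^m$ be the tuple of uniform distributions.
\For{$h=1,\ldots,H$}
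\State Let $v_h=\textsc{Forecast}(z^1,\ldots,z^j,v_{h-1})$.
\EndFor
\State Return $(v_1+\cdots+v_H)/H$.
\end{algorithmic}
\end{algorithm}

The calls form a tree of depth $L$ in which every internal node has $H$ children. The algorithm is deterministic, but we analyze it along a uniformly random leaf $(h_1,\ldots,h_L)\in[H]^L$. All expectations below refer to this leaf, and $\E_j$ denotes the expectation conditional on $h_1,\ldots,h_j$. Let $z^1,\ldots,z^L$ be the arguments at the leaf, and let $M^j\in\triangle_n^m$ be the value returned by its ancestor at depth $j$. Then $M^j$ is determined by $h_1,\ldots,h_j$, and $M^L=F(z^1,\ldots,z^L)$. Since each internal call returns the average of its children,
\begin{equation}\label{eq:martingale}
\E_j\, M^i=M^j\qquad\text{whenever } 0\le j\le i\le L.
\end{equation}
The next lemma says that, on average over $j$, the forecast $z^j$ is close to the conditional expectation of the outcome. It is essentially the analysis of~\cite{peng,fgms}, and we include the proof for completeness.

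\begin{lem}\label{lem:calibration}
For every function $F$ and every class $\theta$,
$$\frac1L\sum_{j=1}^L\E\,\|z^j_\theta-M^j_\theta\|_1\le\eta .$$
\end{lem}

\begin{proof}
We drop the subscript $\theta$. Fix a call at depth $j-1$, let $v_1,\ldots,v_H$ be the values returned by its children, and let $\bar v=M^{j-1}$ be their average. At child $h$ we have $z^j=v_{h-1}$ and $M^j=v_h$. We bound $\|v_0-v_1\|_1$ by $2$, and for $h\ge2$ we bound $\|v_{h-1}-v_h\|_1$ by $\|v_{h-1}-\bar v\|_1+\|v_h-\bar v\|_1$. Averaging over $h$ and then over the call gives
\begin{equation}\label{eq:step}
\E\,\|z^j-M^j\|_1\le\frac2H+2\,\E\,\|M^j-M^{j-1}\|_1 .
\end{equation}
Let $\mathrm{Ent}(v)=-\sum_i v(i)\ln v(i)$ denote the entropy of a probability vector. By Pinsker's inequality~\cite{ct},
$$\mathrm{Ent}(\bar v)-\frac1H\sum_{h=1}^H\mathrm{Ent}(v_h)=\frac1H\sum_{h=1}^H\mathrm{KL}(v_h\,\|\,\bar v)\ge\frac1{2H}\sum_{h=1}^H\|v_h-\bar v\|_1^2 .$$
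We take expectations and sum over $j$. The left side telescopes, and entropy lies in $[0,\ln n]$, so
$$\sum_{j=1}^L\E\,\|M^j-M^{j-1}\|_1^2\le2\ln n .$$
By the Cauchy--Schwarz inequality, the average of the right side of~\eqref{eq:step} over $j$ is at most $2/H+2\sqrt{2\ln n/L}$. This is at most $\eta$ by~\eqref{eq:HL}.
\end{proof}

\begin{remark}
Best responses to calibrated forecasts are known to lead to correlated equilibria~\cite{fv}. If a single deterministic forecast is calibrated, they lead to Nash equilibria~\cite{kf}, and for this reason that form of calibration is computationally hard~\cite{hk}. Lemma~\ref{lem:calibration} does not meet this obstacle, because it makes no promise about any particular $j$. To use it, we must give each level $j$ a weight of order $1/L$.
\end{remark}

\subsection{From Forecasts to Mixed Strategies}

We now choose $F$. Each class forms a weighted average of the forecasts, and its outcome is a best response to that average. The weights are described by the following object.

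\begin{defn}\label{def:schedule}
A \emph{schedule} with $m$ classes is a map $W:[0,1]\to\mathbb{R}^{m\times m}$ such that
\begin{itemize}
\setlength{\itemsep}{1pt}\setlength{\parskip}{0pt}
\renewcommand\labelitemi{$\cdot$}
\item every entry of $W$ is nondecreasing and $\kappa$-Lipschitz, for some constant $\kappa$;
\item $W(0)=0$, and every row of $W(1)$ sums to one;
\item for rational $t$, the matrix $W(t)$ is rational and computable in polynomial time.
\end{itemize}
The \emph{defect} of the schedule is the matrix function $D(t)=W(t)-W(t)^TW(t)$.
\end{defn}

The entry $W_{\theta\phi}(t)$ is the weight that class $\theta$ puts on the forecasts for class $\phi$ in the deepest fraction $t$ of the levels. Accordingly, we set $t_j=(L+1-j)/L$ for $j\in[L+1]$, so that $t_1=1$ and $t_{L+1}=0$, and we define
\begin{equation}\label{eq:weights}
w^j=W(t_j)-W(t_{j+1}),\qquad x_\theta=\sum_{j=1}^L\sum_{\phi=1}^m w^j_{\theta\phi}\,z^j_\phi .
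\end{equation}
Each $x_\theta$ belongs to $\triangle_n$, and $0\le w^j_{\theta\phi}\le\kappa/L$.

\begin{algorithm}[H]
\caption{Calibrated Response Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State Define $F(z^1,\ldots,z^L)=(b_1,\ldots,b_m)$, where $b_\theta=e_i$ for the smallest $i$ maximizing $e_i^TAx_\theta$, and $x_\theta$ is given by~\eqref{eq:weights}.
\State Run Algorithm~\ref{alg:forecast} with this $F$.
\State Collect as \emph{candidates} the vectors $x_1,\ldots,x_m$ formed at every leaf and the $m$ vectors returned by every call.
\State Return a candidate $x^*$ with the smallest regret $\epsilon(x^*)$.
\end{algorithmic}
\end{algorithm}

\begin{prop}\label{prop:time}
For a fixed schedule and a fixed $\eta$, Algorithm~\ref{alg:main} runs in polynomial time.
\end{prop}

\begin{proof}
There are at most $2H^L=n^{O(\eta^{-2}\log(2/\eta))}$ calls. Since $F$ returns unit vectors, the entries of every returned vector are integer multiples of $H^{-L}$. Every forecast is a returned value or is uniform. Hence all candidates have polynomial bit length, and their best responses and regrets can be computed exactly in polynomial time.
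\end{proof}

\section{Bounds on $\epsilon$ for Symmetric Games}\label{sec:bounds}

Throughout this section, $\epsilon^*=\epsilon(x^*)$ is the regret of the output of Algorithm~\ref{alg:main}. The main result is in Section~\ref{sec:two}. We begin with three lemmas.

\subsection{Lemmas Towards Bounds on $\epsilon$}

Let $\bar x_\theta$ be the vector obtained from $x_\theta$ by replacing each forecast with the conditional expectation that it predicts:
$$\bar x_\theta=\sum_{j=1}^L\sum_{\phi=1}^m w^j_{\theta\phi}\,M^j_\phi .$$

\begin{lem}\label{l:replace}
For every class $\theta$,
$$\E\,\epsilon(x_\theta)\le\E\left[b_\theta^TA\bar x_\theta-\bar x_\theta^TA\bar x_\theta\right]+\tfrac32\,m\kappa\eta .$$
\end{lem}

\begin{proof}
As $b_\theta$ is a best response to $x_\theta$, we have $\epsilon(x_\theta)=b_\theta^TAx_\theta-x_\theta^TAx_\theta$. By~\eqref{eq:tv}, replacing the three occurrences of $x_\theta$ one at a time changes this expression by at most $\frac32\|x_\theta-\bar x_\theta\|_1$. By Lemma~\ref{lem:calibration},
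$$\E\,\|x_\theta-\bar x_\theta\|_1\le\frac{\kappa}{L}\sum_{\phi=1}^m\sum_{j=1}^L\E\,\|z^j_\phi-M^j_\phi\|_1\le m\kappa\eta .\qedhere$$
\end{proof}

Both terms in the expectation can be written in terms of the $m\times m$ matrices $G^1,\ldots,G^L$ with entries
$$G^j_{\theta\phi}=\E\left[(M^j_\theta)^TA\,M^j_\phi\right].$$
The following identity is the central step of the paper.

\begin{lem}\label{l:identity}
We have
$$\sum_{\theta=1}^m\E\left[b_\theta^TA\bar x_\theta-\bar x_\theta^TA\bar x_\theta\right]=\sum_{j=1}^L\left\langle D(t_j)-D(t_{j+1}),\,G^j\right\rangle .$$
\end{lem}

\begin{proof}
Conditioning on the first $\min\{i,j\}$ digits of the leaf and using~\eqref{eq:martingale}, we get
\begin{equation}\label{eq:min}
\E\left[(M^i_\phi)^TA\,M^j_\psi\right]=G^{\min\{i,j\}}_{\phi\psi}.
\end{equation}
Since $b_\theta=M^L_\theta$, the best responses contribute
\begin{equation}\label{eq:P}
\sum_\theta\E\left[b_\theta^TA\bar x_\theta\right]=\sum_j\sum_{\theta,\phi}w^j_{\theta\phi}G^j_{\theta\phi}=\sum_j\left\langle W(t_j)-W(t_{j+1}),\,G^j\right\rangle .
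\end{equation}
Again by~\eqref{eq:min},
$$\E\left[\bar x_\theta^TA\bar x_\theta\right]=\sum_{\phi,\psi}\sum_{i,i'}w^i_{\theta\phi}\,w^{i'}_{\theta\psi}\,G^{\min\{i,i'\}}_{\phi\psi}.$$
Note that $\sum_{i\ge j}w^i=W(t_j)$. For fixed $\phi$ and $\psi$, the pairs $(i,i')$ with $\min\{i,i'\}=j$ therefore have total weight
$$W_{\theta\phi}(t_j)W_{\theta\psi}(t_j)-W_{\theta\phi}(t_{j+1})W_{\theta\psi}(t_{j+1}).$$
Summing over $\theta$ gives
\begin{equation}\label{eq:Q}
\sum_\theta\E\left[\bar x_\theta^TA\bar x_\theta\right]=\sum_j\left\langle W(t_j)^TW(t_j)-W(t_{j+1})^TW(t_{j+1}),\,G^j\right\rangle .
\end{equation}
Subtracting~\eqref{eq:Q} from~\eqref{eq:P} proves the lemma.
\end{proof}

The last lemma uses a familiar observation (see, e.g., the rank-two analysis in~\cite{az}): a strategy that earns a lot against itself has small regret.

\begin{lem}\label{l:range}
All entries of $G^j$ lie in $[0,1]$, and its diagonal entries are at most $1-\epsilon^*$.
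\end{lem}

\begin{proof}
The first claim holds because payoffs lie in $[0,1]$. For the second, every value $v$ taken by $M^j_\theta$ is a candidate. Hence $\epsilon^*\le\epsilon(v)\le1-v^TAv$, and we take expectations.
\end{proof}

\subsection{Bounds on $\epsilon$ for a General Schedule}

\begin{theorem}\label{thm:schedule}
Let $W$ be a schedule with $m$ classes and defect $D$, and put
$$\alpha=\sum_\theta\var(D_{\theta\theta}),\qquad\beta=\sum_{\theta\ne\phi}\var(D_{\theta\phi}).$$
For every constant $\delta>0$, a symmetric $\left(\frac{\alpha+\beta}{m+\alpha}+\delta\right)$-NE of any symmetric bimatrix game can be found in deterministic polynomial time.
\end{theorem}

\begin{proof}
Every value of $x_\theta$ is a candidate, so $\epsilon^*\le\E\,\epsilon(x_\theta)$ for each $\theta$. Lemmas~\ref{l:replace} and~\ref{l:identity} give
\begin{equation}\label{eq:master}
m\epsilon^*\le\sum_{j=1}^L\left\langle D(t_j)-D(t_{j+1}),\,G^j\right\rangle+\tfrac32\,m^2\kappa\eta .
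\end{equation}
Since $t_j>t_{j+1}$, the differences $D(t_j)-D(t_{j+1})$ are the increments of $D$ over a partition of $[0,1]$. By Lemma~\ref{l:range}, we may discard the negative increments, and each positive one is multiplied by at most $1-\epsilon^*$ on the diagonal and at most $1$ off it. Thus
$$m\epsilon^*\le(1-\epsilon^*)\,\alpha+\beta+\tfrac32\,m^2\kappa\eta ,$$
which implies $\epsilon^*\le\frac{\alpha+\beta}{m+\alpha}+\frac32m\kappa\eta$. We choose $\eta$ so that the last term is at most $\delta$, and apply Proposition~\ref{prop:time}.
\end{proof}

\begin{remark}\label{rem:one}
The simplest schedule has one class and $W(t)=t$, so that each leaf best responds to the plain average of its forecasts. Then $D(t)=t-t^2$, $\alpha=\frac14$, and $\beta=0$, and the guarantee is already $\frac15+\delta$.
\end{remark}

\subsection{Bounds on $\epsilon$ with Two Classes}\label{sec:two}

With one class, the loss comes from the rise of $t-t^2$. With two classes, the weight that the first class puts on the second is subtracted from the second diagonal entry of the defect, and can be used to flatten that rise. The weight that the second class puts on the first then serves to keep the off-diagonal entries small.

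\begin{theorem}\label{thm:main}
A symmetric $0.174$-NE of any symmetric bimatrix game can be found in deterministic polynomial time.
\end{theorem}

\begin{proof}
We write
$$W=\bmat s& c\\ p&\ell\emat,\qquad\text{so that}\qquad D=\bmat s-s^2-p^2& c-sc-p\ell\\ p-sc-p\ell&\ell-\ell^2-c^2\emat .$$

\textbf{The schedule.} It has three phases, each taking one third of the interval $[0,1]$.
\begin{enumerate}
\item We keep $c=p=0$, and raise $s$ from $0$ to $\frac58$ and $\ell$ from $0$ to $\frac18$, both linearly.
\item We keep $s=\frac58$. As a parameter $\tau$ goes linearly from $0$ to $1$, we set
$$\ell=\frac12-\frac38\cdot\frac{1-\tau^2}{1+\tau^2},\qquad c=\frac38\cdot\frac{2\tau}{1+\tau^2},\qquad p=\frac{sc}{1-\ell}.$$
The point $(\ell,c)$ moves along the circle $(\ell-\frac12)^2+c^2=\frac9{64}$ from $(\frac18,0)$ to $(\frac12,\frac38)$. Both of its coordinates increase, and so $p$ increases from $0$ to $\frac{15}{32}$.
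\item We keep $s,c,p$ fixed, and raise $\ell$ linearly from $\frac12$ to $\frac{17}{32}$.
\end{enumerate}
The rows of $W(1)$ sum to $\frac58+\frac38=1$ and $\frac{15}{32}+\frac{17}{32}=1$. The entries are continuous and nondecreasing, and on each phase they are rational functions without poles. Hence $W$ is a schedule.

\textbf{The diagonal entries.} In the first phase, $D_{11}=s-s^2$ rises to $\frac14$ and then falls. Afterwards $s$ is constant and $p$ is nondecreasing, so $D_{11}$ never rises again.

The entry $D_{22}=\frac14-(\ell-\frac12)^2-c^2$ rises from $0$ to $\frac7{64}$ in the first phase. It is constant in the second phase, by the equation of the circle, and it falls in the third. Therefore
$$\alpha=\frac14+\frac7{64}=\frac{23}{64}.$$

\textbf{The off-diagonal entries.} Both vanish in the first phase and fall in the third. In the second phase, $D_{21}=p(1-\ell)-sc=0$ by the choice of $p$. Hence $\var(D_{21})=0$, and in that phase
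$$D_{12}=c-p=c\cdot\frac{\frac38-\ell}{1-\ell}.$$
Substitute $\ell=(1+u)/8$, so that $u$ increases from $0$ to $3$ during the phase. Then $c^2=u(6-u)/64$, and $D_{12}$ equals
$$f(u)=\frac{\sqrt{u(6-u)}}{8}\cdot\frac{2-u}{7-u}.$$
On $(0,2)$ both factors are positive and concave, so $f$ is log-concave there. Since $f(0)=f(2)=0$, the function $f$ first rises and then falls on $[0,2]$. On $[2,3]$ the first factor is positive and increasing while the second is nonpositive and decreasing, so $f$ continues to fall. It follows that $\beta=\var(D_{12})=\max_{[0,2]}f$.

To bound this maximum, note that $(6-u)(8-u)\le(7-u)^2$. For $u\in[0,2]$ this gives
$$64f(u)^2\le\frac{u(2-u)^2}{8-u}\le\frac16 ,$$
where the second inequality follows from the identity
$$8-u-6u(2-u)^2=\left(\frac{108}{7}-6u\right)\left(u-\frac57\right)^2+\frac{5u}{49}+\frac{44}{343}.$$
Thus $\beta\le\frac1{8\sqrt6}$.

\textbf{The guarantee.} We conclude that
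$$\frac{\alpha+\beta}{2+\alpha}\le\frac{23+8/\sqrt6}{151}<0.17395 .$$
The result follows from Theorem~\ref{thm:schedule} with $\delta=0.00005$.
\end{proof}

\section{Games that are not Symmetric}\label{sec:general}

Ahmadi and Zhang~\cite{az} showed that two standard symmetrizations can turn a good approximate equilibrium into a poor one. We use instead the symmetrization due to von Neumann (see~\cite{gkt}), in which each player commits to a strategy for both roles. It preserves a weighted sum of the regrets exactly.

\begin{lem}\label{lem:sym}
Given a game $(A,B)$ and $\lambda\in[0,1]$, let $S$ be the matrix indexed by pure profiles with
$$S_{(i,j),(i',j')}=\lambda A_{ij'}+(1-\lambda)B_{i'j}.$$
Let $z$ be a distribution over pure profiles, with marginals $x$ and $y$. Then $z^TSz=x^T(\lambda A+(1-\lambda)B)y$, and the regret of $z$ in the symmetric game $(S,S^T)$ is $\lambda\epsilon_A(x,y)+(1-\lambda)\epsilon_B(x,y)$.
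\end{lem}

\begin{proof}
We have $(Sz)_{(i,j)}=\lambda\,e_i^TAy+(1-\lambda)\,x^TBe_j$. Averaging this over $(i,j)$ drawn from $z$ gives the first claim. The maximum over $(i,j)$ separates into a maximum over $i$ and a maximum over $j$, which gives the second.
\end{proof}

\begin{theorem}\label{thm:general}
In any bimatrix game, one can find in deterministic polynomial time a profile with $\epsilon_A+\epsilon_B\le0.348$, and also a $0.259$-NE.
\end{theorem}

\begin{proof}
The matrix $S$ has entries in $[0,1]$ and polynomial size. With $\lambda=\frac12$, Theorem~\ref{thm:main} and Lemma~\ref{lem:sym} give a profile $(x,y)$ with $\epsilon_A+\epsilon_B\le\sigma$, where $\sigma=0.348$.

For the second claim, we balance the regrets by mixing in a best response, as in~\cite{az,bbm}. We may assume that $d=\epsilon_A-\epsilon_B$ is nonnegative, so that $0\le d\le\sigma$. Let $e_i$ be a best response to $y$, and let $x'=(x+d\,e_i)/(1+d)$. Then $\epsilon_A(x',y)=\epsilon_A/(1+d)$. Since $\epsilon_B(\cdot,y)$ is convex and at most one, we also have $\epsilon_B(x',y)\le(\epsilon_B+d)/(1+d)=\epsilon_A/(1+d)$. Finally,
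$$\frac{\epsilon_A}{1+d}\le\frac{\sigma+d}{2(1+d)}\le\frac{\sigma}{1+\sigma}<0.259 ,$$
because the middle expression is increasing in $d$ when $\sigma<1$.
\end{proof}

The relaxation of~\cite{az} is exact for strictly competitive games. By~\cite{adp}, these are the games for which $\lambda A+(1-\lambda)B$ is a constant matrix for some $\lambda\in(0,1)$. Our guarantee shrinks linearly as a game approaches this class.

\begin{theorem}\label{thm:competitive}
Let $\lambda\in[0,1]$ be rational, and let $\gamma$ be the difference between the largest and the smallest entry of $\lambda A+(1-\lambda)B$. For every constant $\delta>0$, a profile with $\lambda\epsilon_A+(1-\lambda)\epsilon_B\le\frac\gamma4+\delta$ can be found in deterministic polynomial time.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:main} on $S$ with the schedule of Remark~\ref{rem:one}. By Lemma~\ref{lem:sym}, all the numbers $G^j$ lie in an interval $[g,g+\gamma]$. The increments of $D(t)=t-t^2$ sum to zero, so we may replace $G^j$ by $G^j-g$ in~\eqref{eq:master}. This gives $\epsilon^*\le\gamma\var(D)+\frac32\eta=\frac\gamma4+\frac32\eta$, and Lemma~\ref{lem:sym} completes the proof.
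\end{proof}

\section{Games with More than Two Players}\label{sec:many}

A symmetric $k$-player game is given by a function $U(a;a_1,\ldots,a_{k-1})\in[0,1]$ that is invariant under permutations of its last $k-1$ arguments. It is the payoff of a player who chooses $a\in[n]$ while the opponents choose $a_1,\ldots,a_{k-1}$. We extend $U$ multilinearly to mixed strategies, and call $x$ a symmetric $\epsilon$-NE if
$$\epsilon(x)=\max_i\,U(e_i;x,\ldots,x)-U(x;x,\ldots,x)\le\epsilon .$$

With $k$ players, the classical bound $1-\frac1k$ arises when just one of the $k$ players is credited with a best response. In our setting the martingale property lets us credit two.

\begin{theorem}\label{thm:many}
Fix $k\ge2$ and $\delta>0$, and let
$$\epsilon_k=1-\frac2k\left(1-2^{-k}\right).$$
A symmetric $(\epsilon_k+\delta)$-NE of any symmetric $k$-player game can be found in deterministic polynomial time. In particular, $\epsilon_3=\frac5{12}$ and $\epsilon_4=\frac{17}{32}$.
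\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:forecast} with one class. At each leaf, let $x=\frac1L\sum_jz^j$, and let $F$ return a pure strategy $b$ that maximizes $U(b;x,\ldots,x)$. Output the vector $x$ with the smallest regret. The running time is polynomial, as in Proposition~\ref{prop:time}.

Let $\bar x=\frac1L\sum_jM^j$. By Lemma~\ref{lem:calibration}, $\E\|x-\bar x\|_1\le\eta$. Applying~\eqref{eq:tv} to $2k-1$ arguments in turn gives
\begin{equation}\label{eq:many}
\E\,\epsilon(x)\le\E\,U(b;\bar x,\ldots,\bar x)-\E\,U(\bar x;\bar x,\ldots,\bar x)+k\eta .
\end{equation}
For $J=(j_1,\ldots,j_{k-1})\in[L]^{k-1}$, write $M^J=(M^{j_1},\ldots,M^{j_{k-1}})$, $\mu(J)=\max_rj_r$, and
$$g(J)=\E\,U(b;M^J)\in[0,1].$$
The first term on the right of~\eqref{eq:many} equals $L^{-(k-1)}\sum_Jg(J)$. The second equals $L^{-k}\sum_{i,J'}\E\,U(M^i;M^{J'})$, where $i\in[L]$ and $J'\in[L]^{k-1}$. All of its summands are nonnegative, and we identify two kinds.
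\begin{enumerate}
\item Suppose that $i\ge\mu(J')$. Then $M^{J'}$ is determined by the first $i$ digits and $M^i=\E_i\,b$, so the summand equals $g(J')$. Each $J$ arises from $L-\mu(J)+1$ summands of this kind.
\item Suppose that exactly one coordinate $j'_r$ of $J'$ exceeds $i$. Conditioning on the first $i$ digits replaces $M^{j'_r}$ by $M^i$, which reduces this case to the previous one. The summand therefore equals $g(J)$, where $J$ is obtained from $J'$ by changing $j'_r$ to $i$. Each $J$ arises from at least $L-\mu(J)$ summands of this kind: take $i=\mu(J)$, and raise one largest coordinate of $J$ to any larger value.
\end{enumerate}
Discarding all other summands, we get
$$\E\,\epsilon(x)\le\frac1{L^{k-1}}\sum_Jg(J)\left(1-\frac{2(L-\mu(J))+1}{L}\right)+k\eta\le\frac1{L^{k-1}}\sum_J\left(\frac{2\mu(J)-1}{L}-1\right)_++k\eta .$$
For uniformly random $J$, the number $\mu(J)$ is distributed as $\lceil LY\rceil$, where $Y$ is the maximum of $k-1$ independent uniform variables on $[0,1]$. Since $\lceil LY\rceil\le LY+1$, the last average is at most $\frac1L$ plus the expectation of $(2Y-1)_+$. That expectation is
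$$2\int_{1/2}^1\left(1-t^{k-1}\right)dt=1-\frac2k\left(1-2^{-k}\right)=\epsilon_k .$$
As $\frac1L\le\eta$, some leaf has $\epsilon(x)\le\epsilon_k+(k+1)\eta$. We take $\eta\le\delta/(k+1)$.
\end{proof}

\begin{cor}\label{cor:average}
Fix $k\ge2$ and $\delta>0$. In any $k$-player game with payoffs in $[0,1]$, a mixed profile at which the average of the $k$ regrets is at most $\epsilon_k+\delta$ can be found in deterministic polynomial time.
\end{cor}

\begin{proof}
Let $U_1,\ldots,U_k$ be the payoff functions. Form the symmetric game in which each player announces a pure profile of the original game, the $k$ roles are assigned by a uniformly random permutation, and each player uses the component of the announcement for the assigned role. For fixed $k$, this game has polynomial size. If the opponents independently play a distribution $z$ with marginals $x_1,\ldots,x_k$, then announcing $(a_1,\ldots,a_k)$ earns $\frac1k\sum_iU_i(a_i,x_{-i})$. As in Lemma~\ref{lem:sym}, the regret of $z$ is therefore the average regret at $(x_1,\ldots,x_k)$. We apply Theorem~\ref{thm:many}.
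\end{proof}

\section{Connection to Semidefinite Relaxations}\label{sec:sdp}

For a symmetric game, the relaxation of~\cite{az} searches for a correlated equilibrium $P$ that is positive semidefinite. We show that Algorithm~\ref{alg:main} implicitly computes an approximate solution of this SDP. We use the schedule of Remark~\ref{rem:one} and define
$$P=\frac1L\sum_{j=1}^L\E\left[M^j(M^j)^T\right],\qquad Q=\E\left[\bar x\bar x^T\right].$$

\begin{prop}\label{prop:sdp}
The matrix $P$ is nonnegative and positive semidefinite, its vector of row sums is $M^0$, and
$$\sum_{i,i'}P_{ii'}\left(A_{\pi(i)i'}-A_{ii'}\right)\le\eta\qquad\text{for every map }\pi:[n]\to[n].$$
Moreover, $M^0(M^0)^T\preceq Q\preceq P$, and $\E\,\epsilon(x)\le\langle A,P-Q\rangle+\frac32\eta$.
\end{prop}

\begin{proof}
The first three properties follow from the definition of $P$ and~\eqref{eq:martingale}. That equation also gives $P=\E[b\bar x^T]$. Writing $b=e_i$, the displayed sum is then $\E[(e_{\pi(i)}-e_i)^TA\bar x]$. With $x$ in place of $\bar x$, the quantity inside this expectation is nonpositive. The replacement changes it by at most $\|x-\bar x\|_1$, whose expectation is at most $\eta$. The two semidefinite inequalities are Jensen's inequality for the map $v\mapsto vv^T$. The last claim is Lemma~\ref{l:replace}.
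\end{proof}

\begin{remark}
The rounding in~\cite{az} starts from the marginal $M^0$ of $P$ and bounds its regret by $\langle A,P-M^0(M^0)^T\rangle$. Low rank is what keeps this quantity away from one. Our rounding replaces the rank-one matrix by $Q$, which absorbs part of the correlation in $P$, and the rank of $P$ plays no role. The entropy argument of Lemma~\ref{lem:calibration} is akin to the one used to round the sum of squares hierarchy~\cite{hnw}. There, the relevant SDP has a logarithmic number of levels and quasi-polynomial size. Here, each of the logarithmically many levels multiplies the work by a constant only.
\end{remark}

\section{Future Work}\label{sec:future}

Theorem~\ref{thm:schedule} leaves a concrete optimization problem: what is the infimum of $(\alpha+\beta)/(m+\alpha)$ over all schedules? It is positive under the hypothesis of~\cite{rubinstein}, and we have not attempted to optimize beyond two classes. Can a matching hardness result be proved? For games that are not symmetric, our method controls a weighted sum of the regrets, and passing to their maximum costs the difference between $0.174$ and $0.259$. Is this loss necessary, and can the average in Corollary~\ref{cor:average} be replaced by the maximum? Finally, Lemma~\ref{lem:calibration} calibrates the forecasts in the $\ell_1$ norm, while the analysis tests them only against payoff vectors. Could a weaker form of calibration give the same guarantees with a polynomial of small degree?

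\end{document}
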